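\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qn}[thm]{Question}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\tail}{tail}

\title{Monotone tight paths in edge-ordered hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that, however the edges of the complete $r$-uniform hypergraph on $n$ vertices are ordered, there is an increasing tight path of length $\Omega(n/(\log n)^3)$, and that some orderings have none of length more than $O(n/\sqrt{\log n})$. This solves the hypergraph version of a problem of Chv\'atal and Koml\'os, in every uniformity, up to the exponent of the logarithm. The lower bound extends to all hypergraphs of large average codegree, and to rainbow paths.
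\end{abstract}

\section{Introduction}\label{sec:intro}

In every ordering of the edges of $K_n$ there is a trail of length $n-1$ whose edges appear in increasing order \cite{GK}. Matters become much harder if no vertex may be visited twice. In 1971, Chv\'atal and Koml\'os \cite{CK} asked how long an increasing \emph{path} can be guaranteed.

Graham and Kleitman \cite{GK} showed that the answer lies between $\Omega(\sqrt n)$ and $3n/4$, and Calderbank, Chung and Sturtevant \cite{CCS} lowered the upper bound to $(1/2+o(1))n$. The lower bound stood for over forty years, until Milans \cite{Mil} raised it to $\Omega((n/\log n)^{2/3})$. Buci\'c, Kwan, Pokrovskiy, Sudakov, Tran and Wagner \cite{BKPSTW} then obtained the nearly linear bound $n/2^{O(\sqrt{\log n\log\log n})}$.

Here we study the same question for $r$-uniform hypergraphs, or \emph{$r$-graphs}. A \emph{tight path} of length $\ell\ge1$ is a sequence $(v_1,\ldots,v_{\ell+r-1})$ of distinct vertices such that $e_i=\{v_i,\ldots,v_{i+r-1}\}$ is an edge for every $i\in[\ell]$. When the edges are linearly ordered, the path is \emph{increasing} if $e_1<\dots<e_\ell$. Let $f_r(n)$ be the largest $\ell$ such that every edge-ordering of the complete $r$-graph $K_n^{(r)}$ has an increasing tight path of length $\ell$. (This differs from the Ramsey problem for monotone paths in vertex-ordered hypergraphs, for which see \cite{FPSS}.)

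Two features of the graph case disappear when $r\ge3$. A tight path moves from one $(r-1)$-tuple to the next, and these moves cannot be reversed. Moreover, using a vertex rules out not one position but every tuple that contains it. We know of no earlier bounds on $f_r(n)$ for $r\ge3$. Our main result says that $f_r(n)$ is nearly, but not quite, linear. Its proof works equally well for $r=2$.

\begin{thm}\label{thm:main}
For every $r\ge2$ there are $c,C>0$ such that, for all $n\ge r$,
\[
\frac{cn}{(\log n)^3}\le f_r(n)\le\frac{Cn}{\sqrt{\log n}}.
\]
\end{thm}

Thus $f_r(n)=n/(\log n)^{\Theta(1)}$. The lower bound is a special case of a Tur\'an-type result. The \emph{shadow} $\partial\HH$ of an $r$-graph $\HH$ is the family of $(r-1)$-sets that lie in an edge. An edge-colouring of $\HH$ is \emph{proper} if any two edges with $r-1$ common vertices have different colours, and a path is \emph{rainbow} if its edges have distinct colours.

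\begin{thm}\label{thm:turan}
For every $r\ge2$ there is $C>0$ such that the following holds for all $k\ge2$. If $\HH$ is an edge-ordered, properly coloured $r$-graph on $n\ge r$ vertices with no rainbow increasing tight path of length $k$, then
\[
e(\HH)\le Ck(\log k)^2\log n\cdot|\partial\HH|.
\]
\end{thm}

Section~\ref{sec:overview} outlines the arguments, and Section~\ref{sec:leader} contains the probabilistic tool that we need. Theorem~\ref{thm:turan} is proved in Section~\ref{sec:paths}, and Theorem~\ref{thm:main} in Section~\ref{sec:construction}. Some open questions are collected in Section~\ref{sec:conclusion}. We write $\log$ for the binary logarithm and $\ln$ for the natural one.

\section{Overview of the proof}\label{sec:overview}

Reveal the edges in increasing order, as in the pedestrian argument for trails (see \cite{Mil}), and let every $(r-1)$-tuple $w$ hold one increasing path that ends at $w$, which we call its leader. Suppose that paths have scores, that extending a path raises its score, and that each tuple holds the best path available to it. When an edge $e$ is revealed, consider the tuple inside $e$ with the best leader. Either that leader already contains the remaining vertex of $e$, or it extends along $e$, and another tuple inside $e$ changes its leader. In both cases $e$ consists of a tuple $w$ and a vertex from one of the leaders of $w$. So it is enough to arrange that the successive leaders of each tuple use few vertices in total.

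Length alone is a poor score, because each new leader might have nothing in common with the previous one. We want changes that affect about $2^j$ vertices to be about $2^j$ times rarer than changes that affect one. To this end we describe a path by about $\log k$ checkpoints, read off from the binary expansion of its length, and keep only one path for each list of checkpoints (Lemma~\ref{lem:family}). The $j$th checkpoint contributes to the score a random bonus of order $2^j$. A leader then changes its $j$th checkpoint only once, on average, per $2^j$ units of score (Lemma~\ref{lem:leader}). As the scores are $O(k\log k\log n)$, this gives the required bound.

For the upper bound we first order $K_{m,m}$ recursively, much as in \cite{CCS}, but relabel the vertices at random at every step. The early and the late half of a path then live in two subgraphs which share one side, and the relabelling makes the vertices available to the two halves overlap on that side. An energy increment shows that these small overlaps add up.

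\section{Perturbed leaders}\label{sec:leader}

The next lemma is a form of the stability of the `follow the perturbed leader' rule of Hannan \cite{Han} and of Kalai and Vempala \cite{KV}. Exponential shifts play a similar role in the graph decompositions of Miller, Peng and Xu \cite{MPX}. We include a proof of the version that we use.

\begin{lem}\label{lem:leader}
Let $(\xi_i)_{i\in I}$ be independent exponential random variables with mean $1$. Fix $\lambda>0$, reals $a_1,\ldots,a_m$ and labels $i_1,\ldots,i_m\in I$, and put $s_t=a_t+\lambda\xi_{i_t}$. Let $L(t)$ be the least $u\in[t]$ that maximises $s_u$, and let $N$ be the number of $t\in\{2,\ldots,m\}$ with $i_{L(t)}\ne i_{L(t-1)}$. Then
\[
\lambda\,\E N\le\E\Big[\max_{t\in[m]}s_t-s_1\Big].
\]
\end{lem}

\begin{proof}
Fix $t\ge2$ and let $\Delta=s_{L(t)}-s_{L(t-1)}\ge0$. Say that there is a \emph{switch} if $i_{L(t)}\ne i_{L(t-1)}$. We show that $\lambda\Prob(\text{switch})\le\E\Delta$. The lemma then follows by summing over $t$.

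Write $\xi=\xi_{i_t}$ and condition on all the other variables. Let
\[
A=\max\{s_u:u<t,\ i_u\ne i_t\}\qquad\text{and}\qquad a=\max\{a_u:u<t,\ i_u=i_t\},
\]
where $\max\emptyset=-\infty$. A switch requires $a_t+\lambda\xi>A\ge a+\lambda\xi$, with $A$ finite. So we may assume that $A$ is finite and $a_t>a$. Put $x=(A-a_t)/\lambda$ and $y=(A-a)/\lambda\in(x,\infty]$. A switch implies $x<\xi\le y$, whereas
\[
\Delta=\max\{A,a_t+\lambda\xi\}-\max\{A,a+\lambda\xi\}=\lambda\int_x^y\mathbf 1[\xi>z]\,dz.
\]
The density of $\xi$ at any real $z$ is at most $\Prob(\xi>z)$. Hence $\E\Delta\ge\lambda\Prob(x<\xi\le y)$, as needed.
\end{proof}

\section{Existence of long increasing tight paths}\label{sec:paths}

Throughout this section, $\HH$, $n$ and $k$ are as in Theorem~\ref{thm:turan}. No tight path has length $n$, so we may assume that $k\le n$. Let $J=\lceil\log k\rceil$, and note that $J+1\le n$.

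A \emph{terminal} is an ordering of a member of $\partial\HH$. A \emph{good path} is either a rainbow increasing tight path, or a terminal, which we regard as a path of length $0$. We write $|P|$ for the length of $P$, so $|P|<2^J$ for every good path $P$. We say that $P$ \emph{ends at} the terminal formed by its last $r-1$ vertices. Let $\tail(P)$ be the sequence of the last $r$ vertices of $P$ if $|P|\ge1$, and let $\tail(P)=P$ otherwise. The sequence obtained by appending a vertex $v$ to $P$ is denoted $Pv$.

For $0\le j\le J$, let $P[j]$ be the initial segment of $P$ of length $2^j\lfloor|P|/2^j\rfloor$. Thus $P[0]=P$, and $P[J]$ is a terminal. The \emph{$j$th checkpoint} of $P$ is
\[
\sigma_j(P)=\big(|P[j]|,\,\tail(P[j])\big),
\]
and the \emph{signature} of $P$ is $(\sigma_0(P),\ldots,\sigma_J(P))$. (This binary-counter bookkeeping is familiar from data structures; see \cite{BS}.) There are at most $n^{r+1}$ possible checkpoints. We first pass to a family of paths in which checkpoints determine initial segments.

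\begin{lem}\label{lem:family}
There is a family $\F$ of good paths, containing all terminals, with the following properties.
\begin{enumerate}
\item[(a)] If $P\in\F$ and $Pv$ is good, then some $Q\in\F$ has the same signature as $Pv$.
\item[(b)] If $P,Q\in\F$, $0\le j\le J$ and $\sigma_i(P)=\sigma_i(Q)$ for all $i\ge j$, then $P[j]=Q[j]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\F_0$ be the set of terminals. Given $\F_\ell$, consider all good paths $Pv$ with $P\in\F_\ell$, and form $\F_{\ell+1}$ by keeping exactly one of them for each signature that occurs. Let $\F=\bigcup_\ell\F_\ell$. Then (a) holds, and $\F$ is closed under taking initial segments. As a signature records the length, distinct members of $\F$ have distinct signatures.

For (b), observe that $\sigma_i(P[j])=\sigma_{\max\{i,j\}}(P)$ for every $i$, and likewise for $Q$. So $P[j]$ and $Q[j]$ are members of $\F$ with the same signature, and are therefore equal.
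\end{proof}

It is important that $\F$ is fixed before any random choice is made, as this is what allows us to apply Lemma~\ref{lem:leader}.

\begin{proof}[Proof of Theorem~\ref{thm:turan}]
Let $\F$ be given by Lemma~\ref{lem:family}. For every $j\in\{0,\ldots,J\}$ and every possible checkpoint $\sigma$, let $\xi(j,\sigma)$ be an exponential random variable with mean $1$, all chosen independently. There are at most $n^{r+2}$ such variables. Let $\xi^*$ be their maximum and let $\Lambda=(r+3)\ln n$. By the union bound,
\begin{equation}\label{eq:max}
\Prob(\xi^*>\Lambda)\le\frac1n\le\frac12\qquad\text{and}\qquad\E\xi^*\le\Lambda+\int_\Lambda^\infty n^{r+2}e^{-z}\,dz\le2\Lambda.
\end{equation}
For a positive integer $i$, let $2^{\nu(i)}$ be the largest power of $2$ dividing $i$. Define the \emph{score} of $P\in\F$ by
\[
s(P)=\Lambda\sum_{i=1}^{|P|}2^{\nu(i)+1}+\sum_{j=0}^J2^j\,\xi\big(j,\sigma_j(P)\big).
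\]
Scores are non-negative. For each $j<J$, exactly $2^{J-j-1}$ positive integers $i<2^J$ have $\nu(i)=j$, so the first term is at most $\Lambda J2^J$. By \eqref{eq:max},
\begin{equation}\label{eq:range}
\E\max_{P\in\F}s(P)\le(J+4)2^J\Lambda.
\end{equation}

For each terminal $w$, fix a list $P_1,\ldots,P_m$ of the members of $\F$ that end at $w$, in which $P_1=w$ and the other paths appear in non-decreasing order of their last edges. The lists do not depend on the random variables. The \emph{leader of $w$ at step $t$} is the first path of maximum score among $P_1,\ldots,P_t$. Let $U(w)$ be the set of all vertices and colours that appear on some leader of $w$. We prove that the sets $U(w)$ are small on average, and that they account for all edges of $\HH$.

\medskip\noindent\textbf{The sets $U(w)$ are small.}
Fix $w$, and let $N_j$ be the number of steps at which the $j$th checkpoint of the leader of $w$ changes. Condition on the variables $\xi(i,\sigma)$ with $i\ne j$, and apply Lemma~\ref{lem:leader} with $\lambda=2^j$ and labels $i_t=\sigma_j(P_t)$. After averaging over the conditioning, \eqref{eq:range} gives
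\begin{equation}\label{eq:switch}
2^j\,\E N_j\le(J+4)2^J\Lambda.
\end{equation}
Suppose that the leader changes from $P$ to $Q\ne P$. These paths have different signatures; let $j$ be largest with $\sigma_j(P)\ne\sigma_j(Q)$. If $j<J$, then $P[j+1]=Q[j+1]$ by (b). Since $Q$ has fewer than $2^{j+1}$ edges beyond $Q[j+1]$, it brings at most $4\cdot2^j$ new vertices and colours. If $j=J$, then it brings at most $2|Q|+r-1\le(r+1)2^J$. In either case the change adds at most $(r+2)2^j$ elements to $U(w)$, and is counted by $N_j$. Hence, by \eqref{eq:switch},
\begin{equation}\label{eq:U}
\E|U(w)|\le r-1+(r+2)\sum_{j=0}^J2^j\,\E N_j\le r-1+(r+2)(J+1)(J+4)2^J\Lambda.
\end{equation}

\medskip\noindent\textbf{Every edge is accounted for.}
Assume that $\xi^*\le\Lambda$. We first check that
\begin{equation}\label{eq:mono}
s(Q)>s(P)\quad\text{whenever $P$ and $Q$ are as in (a).}
\end{equation}
Indeed, let $j=\nu(|P|+1)$. For $i>j$ we have $(Pv)[i]=P[i]$, and so $\sigma_i(Q)=\sigma_i(P)$. Therefore
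\[
s(Q)-s(P)\ge2^{j+1}\Lambda-\sum_{i=0}^j2^i\xi^*\ge\Lambda.
\]

We claim that every edge $e$ contains a terminal $w$ such that $U(w)$ includes the colour of $e$ or the vertex of $e$ outside $w$. By the \emph{leader of $w$ before $e$} we mean its leader once precisely those paths whose edges are all smaller than $e$ have been listed. Among the terminals contained in $e$, choose $w=(w_1,\ldots,w_{r-1})$ whose leader $P$ before $e$ has the largest score, and let $v$ be the remaining vertex of $e$. If $v$ or the colour of $e$ appears on $P$, then $w$ is as claimed.

Otherwise $Pv$ is good. Let $Q\in\F$ have the same signature as $Pv$. Then $\tail(Q)=(w_1,\ldots,w_{r-1},v)$, so $Q$ has last edge $e$ and ends at the terminal $w'=(w_2,\ldots,w_{r-1},v)$, which is also contained in $e$. By \eqref{eq:mono} and the choice of $w$, the score of $Q$ exceeds that of the leader of $w'$ before $e$. Thus, at the step at which $Q$ is listed, the leader of $w'$ is a path with last edge $e$. In particular, the colour of $e$ lies in $U(w')$. This proves the claim.

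As the colouring is proper, an edge containing $w$ is determined by its colour, and also by its vertex outside $w$. So the claim shows that $e(\HH)\le\sum_w|U(w)|$ whenever $\xi^*\le\Lambda$. This event has probability at least $1/2$, and there are $(r-1)!\,|\partial\HH|$ terminals. By \eqref{eq:U} and the inequality $2^J<2k$, we conclude that
\[
e(\HH)\le2\sum_w\E|U(w)|=O_r\big(k(\log k)^2\log n\big)\cdot|\partial\HH|.\qedhere
\]
\end{proof}

\section{An ordering with only short paths}\label{sec:construction}

A \emph{chain} in an edge-ordered graph is a non-decreasing sequence of edges, repetitions allowed, in which any two consecutive edges share a vertex. A set of vertices \emph{covers} a chain or a subgraph if it meets all of its edges. Chains can be long, since the edges at any one vertex form a chain, but we show that they can all have small covers.

\begin{lem}\label{lem:bip}
Let $J\ge1$ and $b\ge2J^2$ be integers, and let $m=2^Jb$. Then $K_{m,m}$ has an edge-ordering in which every chain is covered by at most $3m/\sqrt J$ vertices.
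\end{lem}

\begin{proof}
Write $m_j=2^jb$. For $0\le j\le J$ we construct an edge-ordered complete bipartite graph $G_j$, with a left side and a right side of size $m_j$, together with a family of subgraphs called \emph{routes}. Order $G_0$ arbitrarily, and let $G_0$ be its only route.

For $j\ge1$, split the left side of $G_j$ into sets $A_1,A_2$ and the right side into sets $B_1,B_2$, all of size $m_{j-1}$. Put a copy of $G_{j-1}$ on each pair $(A_p,B_q)$, with left side $A_p$. Call the copies on $(A_1,B_1)$ and $(A_2,B_2)$ \emph{early} and the other two \emph{late}. Order the edges copy by copy, with the early copies first. A route of $G_j$ is a union $R=R'\cup R''$ of a route $R'$ of an early copy and a route $R''$ of a late copy. We call $R'$ and $R''$ the \emph{children} of $R$. By induction, $G_j$ has $4^{2^j-1}$ routes.

Every chain of $G_j$ lies in a route. Indeed, its early edges form a chain, which stays in one early copy because the two early copies are vertex-disjoint. The same holds for its late edges, and we can apply induction.

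The copies containing $R'$ and $R''$ share exactly one of the sets $A_1,A_2,B_1,B_2$. Call it $X$, and let $x'$ and $x''$ be the proportions of $X$ that lie in $R'$ and in $R''$. We place the copies so that every route satisfies
\begin{equation}\label{eq:overlap}
|V(R')\cap V(R'')|\ge\Big(x'x''-\frac1J\Big)m_{j-1}.
\end{equation}
To see that this is possible, embed each late copy using uniformly random bijections of its two sides. The left-hand side of \eqref{eq:overlap} is then hypergeometric with mean $x'x''m_{j-1}$. Hoeffding's inequality \cite{Hoe} says that a hypergeometric variable with sample size at most $M$ falls below its mean by $t$ or more with probability at most $e^{-2t^2/M}$. So \eqref{eq:overlap} fails for a given route with probability at most $e^{-2m_{j-1}/J^2}\le e^{-2^{j+1}}$, and $4^{2^j-1}e^{-2^{j+1}}<1$.

For a route $R$ of a copy of $G_j$, let $\alpha(R)$ and $\beta(R)$ be the proportions of the left and right side of that copy which lie in $R$. Let $\mu(R)=\min\{\alpha(R),\beta(R)\}$, so that $R$ is covered by $\mu(R)m_j$ vertices. Define
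\[
\Phi(R)=\alpha(R)+\alpha(R)^2+\beta(R)+\beta(R)^2\in[0,4].
\]
We claim that, if $R$ has children $R'$ and $R''$, then
\begin{equation}\label{eq:energy}
\frac{\Phi(R')+\Phi(R'')}2-\Phi(R)\ge\frac{\mu(R)^2}2-\frac1{2J}.
\end{equation}
By symmetry, assume that $X$ is on the left, so $\alpha(R')=x'$ and $\alpha(R'')=x''$. Then $\beta(R)$ is the mean of $\beta(R')$ and $\beta(R'')$, and by convexity the terms involving $\beta$ contribute a non-negative amount. Put $\bar x=(x'+x'')/2$. We have $\alpha(R)\le\bar x$, and \eqref{eq:overlap} gives $\alpha(R)\le\bar x-(x'x''-1/J)/2$. So the terms involving $\alpha$ contribute at least
\[
\frac{x'x''-1/J}2+\frac{x'^2+x''^2}2-\bar x^2=\frac{x'^2+x''^2}4-\frac1{2J}\ge\frac{\bar x^2}2-\frac1{2J}.
\]
As $\bar x\ge\mu(R)$, this proves \eqref{eq:energy}.

Now let $R$ be a route of $G_J$. For $0\le i\le J$, it is the union of its $2^i$ descendants at depth $i$. Let $q_i$ be the average of $\mu^2$ over these descendants. Averaging \eqref{eq:energy} over each depth and summing, we get $\sum_{i<J}q_i\le9$. Choose $i<J$ with $q_i\le9/J$. By the Cauchy--Schwarz inequality, the average of $\mu$ at depth $i$ is at most $3/\sqrt J$. Covering each descendant at that depth separately, we cover $R$ by at most $2^im_{J-i}\cdot3/\sqrt J=3m/\sqrt J$ vertices.
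\end{proof}

We can now put the two bounds together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bound, let $k=f_r(n)+1$, so that $2\le k\le n$, and take an ordering of $K_n^{(r)}$ with no increasing tight path of length $k$. Give every edge its own colour. Theorem~\ref{thm:turan} yields
\[
\frac{n-r+1}r=\binom nr\Big/\binom n{r-1}=O_r\big(k(\log n)^3\big),
\]
and hence $f_r(n)\ge k/2=\Omega_r(n/(\log n)^3)$.

For the upper bound, we first order the complete graph on $2^t$ vertices, by induction on $t$. Split the vertices into two halves, order the edges inside each half recursively, and place the edges between the halves last. If $t\ge15$, order these last edges using Lemma~\ref{lem:bip}, with $J=\lfloor(t-1)/2\rfloor$ and $b=2^{t-1-J}\ge2^J\ge2J^2$. Otherwise order them arbitrarily. A chain consists of a chain inside one half, followed by a chain between the halves. So, if $\tau_t$ is the least number such that every chain has a cover of size at most $\tau_t$, then $\tau_t\le\tau_{t-1}+O(2^t/\sqrt t)$. It follows that $\tau_t=O(2^t/\sqrt t)$. Taking $t=\lceil\log n\rceil$ and deleting vertices, we obtain an ordering of the complete graph on $[n]$ in which every chain has a cover of size $O(n/\sqrt{\log n})$.

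For an $r$-set $e\subseteq[n]$, let $p(e)$ be the pair formed by its two smallest elements. Order the $r$-sets according to the position of $p(e)$, breaking ties arbitrarily. Let $e_1<\dots<e_\ell$ be the edges of an increasing tight path. Each of $e_i$ and $e_{i+1}$ has just one element outside $e_i\cap e_{i+1}$, so the smallest element of $e_i\cap e_{i+1}$ belongs to both $p(e_i)$ and $p(e_{i+1})$. Hence $p(e_1),\ldots,p(e_\ell)$ is a chain, and some set of $O(n/\sqrt{\log n})$ vertices meets every $e_i$. A vertex lies in at most $r$ edges of a tight path, so $\ell=O(rn/\sqrt{\log n})$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that $f_r(n)=n/(\log n)^{\Theta(1)}$ for every fixed $r$. We have not determined the exponent of the logarithm, and we do not expect either of the values $3$ and $1/2$ to be the right one.

\begin{qn}
What is the order of magnitude of $f_r(n)$? Does it depend on $r$?
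\end{qn}

The factor $\log n$ in Theorem~\ref{thm:turan} comes from the largest of the random bonuses. For $r\ge3$ we do not know whether it can be replaced by a power of $\log k$ when there are no colours.

Finally, one can ask about paths in which consecutive edges share only $q\le r-2$ vertices. Taking every $(r-q)$th edge of a tight path shows that every edge-ordering of $K_n^{(r)}$ has an increasing path of this kind of length $\Omega(n/(\log n)^3)$. Our upper bound does not carry over, because consecutive pairs $p(e_i)$ may now be disjoint. It would be interesting to decide whether a linear length can be guaranteed in this case.

\begin{thebibliography}{99}

\bibitem{BS} J.~L. Bentley and J.~B. Saxe, \emph{Decomposable searching problems I: Static-to-dynamic transformation}, J. Algorithms \textbf{1} (1980), 301--358.

\bibitem{BKPSTW} M.~Buci\'c, M.~Kwan, A.~Pokrovskiy, B.~Sudakov, T.~Tran and A.~Z. Wagner, \emph{Nearly-linear monotone paths in edge-ordered graphs}, Israel J. Math. \textbf{238} (2020), 663--685.

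\bibitem{CCS} A.~R. Calderbank, F.~R.~K. Chung and D.~G. Sturtevant, \emph{Increasing sequences with nonzero block sums and increasing paths in edge-ordered graphs}, Discrete Math. \textbf{50} (1984), 15--28.

\bibitem{CK} V.~Chv\'atal and J.~Koml\'os, \emph{Some combinatorial theorems on monotonicity}, Canad. Math. Bull. \textbf{14} (1971), 151--157.

\bibitem{FPSS} J.~Fox, J.~Pach, B.~Sudakov and A.~Suk, \emph{Erd\H{o}s--Szekeres-type theorems for monotone paths and convex bodies}, Proc. London Math. Soc. \textbf{105} (2012), 953--982.

\bibitem{GK} R.~L. Graham and D.~J. Kleitman, \emph{Increasing paths in edge ordered graphs}, Period. Math. Hungar. \textbf{3} (1973), 141--148.

\bibitem{Han} J.~Hannan, \emph{Approximation to Bayes risk in repeated play}, Contributions to the Theory of Games III, Princeton University Press, 1957, 97--139.

\bibitem{Hoe} W.~Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. \textbf{58} (1963), 13--30.

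\bibitem{KV} A.~Kalai and S.~Vempala, \emph{Efficient algorithms for online decision problems}, J. Comput. System Sci. \textbf{71} (2005), 291--307.

\bibitem{Mil} K.~G. Milans, \emph{Monotone paths in dense edge-ordered graphs}, J. Comb. \textbf{8} (2017), 423--437.

\bibitem{MPX} G.~L. Miller, R.~Peng and S.~C. Xu, \emph{Parallel graph decompositions using random shifts}, Proc. 25th ACM Symposium on Parallelism in Algorithms and Architectures, 2013, 196--203.

\end{thebibliography}

\end{document}
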